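\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\dk}{\frac{\dd k}{(2\pi)^3}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\pr}{\preccurlyeq}
\renewcommand{\hat}{\widehat}

\begin{document}

\title{The Lee--Huang--Yang formula for dipolar Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a three-dimensional Bose gas whose pair potential has a repulsive core and a dipole--dipole tail. We prove the two-term low-density expansion of its ground state energy in the thermodynamic limit, with the anisotropic Lee--Huang--Yang coefficient predicted in the physics literature. The admissible potentials are independent of the density and have relative dipolar strengths throughout the stable range.
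\end{abstract}

\maketitle

\section{Introduction}

Building on Bogoliubov's theory \cite{Bog}, Lee, Huang and Yang \cite{LHY} predicted the first two terms of the energy of a dilute Bose gas. For repulsive short-range potentials their formula is now a theorem. The first term is due to Dyson \cite{Dy} and Lieb--Yngvason \cite{LY}. The second is due to Yau--Yin \cite{YY} (upper bound) and Fournais--Solovej \cite{FS1,FS2} (lower bound). Recent upper bounds include hard cores \cite{BBCOS} and the third order term \cite{BOSS}. All these second order lower bounds need $V\ge0$. With an attractive part, lower bounds are available at leading order \cite{Lee,Yin}, and removing the sign condition is one of the open problems listed in \cite{Sol}.

The correction plays a central role for magnetic atoms, whose dipolar interaction is anisotropic, partly attractive and not integrable. Here it was predicted by Sch\"utzhold--Uhlmann--Xu--Fischer \cite{SUXF} and Lima--Pelster \cite{LP}, on the basis of the pseudopotential of Yi and You \cite{YiYou}. Their formula underlies the accepted explanation of dipolar quantum droplets \cite{Cho}. In this paper we derive it from the many-body Schr\"odinger operator.

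\subsection{Model}

Let $\Lambda$ be the torus of side $L$, and consider on symmetric functions in $L^2(\Lambda^N)$
\[
H=\sum_{i=1}^N-\Delta_i+\sum_{i<j}V(x_i-x_j),\qquad V=V_0+bP,\quad b\ge0 .
\]
The core $V_0$ is bounded, measurable, even and compactly supported. The dipolar part is
\[
\hat P(k)=8\pi\frac{k_3^2}{|k|^2}\hat\phi(k)^2,
\]
where $\phi$ is a smooth radial probability density supported in the unit ball. Thus $P$ is bounded, and $P(x)=2(1-3x_3^2/|x|^2)|x|^{-3}$ for $|x|>2$. On $\Lambda$ we use the Fourier series with coefficients $\hat V(k)$, and set $\hat P(0)=0$. We assume that for some $\alpha>0$
\begin{equation}\label{ass}
V_0\ge\alpha\1_{\{|x|\le1\}},\qquad (\alpha+b)^3\le c_0\alpha^2 ,
\end{equation}
where $c_0>0$ is a small constant depending only on $\phi$. Some such condition is needed, because a strong dipolar attraction binds particles.

The zero-energy scattering equation $(-2\Delta+V)f=0$ has a solution with $f\to1$ at infinity (Lemma \ref{lem:sc}). It defines a length $a>0$ by
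\begin{equation}\label{defa}
8\pi a=\int_{\R^3}\big(V_0f+bP(f-1)\big).
\end{equation}
Then $\hat{Vf}(k)=8\pi(a+bk_3^2/|k|^2)+o(1)$ as $k\to0$, which is the Yi--You pseudopotential.

\subsection{Main result}

Let $e_-(\rho)$ and $e_+(\rho)$ be the lower and upper limits of $L^{-3}\inf\sigma(H)$ as $L\to\infty$ with $N/L^3\to\rho$.

\begin{theorem}[Dipolar Lee--Huang--Yang formula]\label{thm}
There is $c_0=c_0(\phi)>0$ such that, under \eqref{ass}, as $\rho\to0$,
\[
e_\pm(\rho)=4\pi a\rho^2+e_2\,\rho^{5/2}+o(\rho^{5/2}),\qquad
e_2=\frac{512\sqrt\pi}{15}\int_0^1(a+bs^2)^{5/2}\,\dd s .
\]
\end{theorem}

Let us comment on the statement and on earlier results.

\begin{itemize}
\item The $s$-wave scattering length is $a_s=a+b/3$, and the relative dipolar strength is $\eps_{dd}=b/(3a_s)$. In these terms $e_2=\frac{512\sqrt\pi}{15}a_s^{5/2}\int_0^1(1-\eps_{dd}+3\eps_{dd}s^2)^{5/2}\dd s$, as predicted in \cite{SUXF,LP}. The convention $\hat P(0)=8\pi/3$ only shifts $H$ by a constant, and turns the first term into $4\pi a_s\rho^2$.

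\item Condition \eqref{ass} does not force $\eps_{dd}$ to be small. If $(V_0,b,\alpha)$ is multiplied by a small $\lambda$, then \eqref{ass} holds and $8\pi a=\lambda\int V_0+O(\lambda^2)$. So $\eps_{dd}$ can be arbitrarily close to any point of the stable range $[0,1)$. The core can also be arbitrarily high: any bounded even potential with a positive lower bound on $|x|\le2$ and a weak enough dipolar tail on $|x|>2$ is admissible. Hard cores are not treated, nor are dipoles close to binding.

\item The closest many-body results for dipoles that we know of are Triay's derivations of dipolar Gross--Pitaevskii theory \cite{Tr1,Tr2}. They are of leading order and use potentials that soften as $N\to\infty$. The second order term has also been studied within the Bogoliubov variational model; see \cite{Tr3}. We are not aware of an earlier Lee--Huang--Yang lower bound for a potential with an attractive part.

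\item For $b=0$ the theorem gives the lower bound without the radial symmetry assumed in \cite{FS1,FS2}. See \cite{RT} for non-radial potentials in the Gross--Pitaevskii regime.
\end{itemize}

\subsection{Proof strategy}

We use the key idea of Nam and Triay \cite{NT}, who developed the method of \cite{BBCS}. They cut off the scattering solution at a length $\ell$ far above the range of the core and far below the healing length. This replaces the interaction by a mean-field one. The cubic term is then treated separately, and Bogoliubov's diagonalization comes last. Their unitary transformations rely on a bounded number of excitations, which is not available in the thermodynamic limit. We carry out the three steps in configuration space instead.

\medskip\noindent{\bf Renormalization.} For $\psi>0$ and a vector field $X=(X_i)$,
\begin{equation}\label{gsr}
\int|\nabla\psi|^2=\int\big(|\nabla\log\psi-X|^2-\operatorname{div}X-|X|^2\big)\psi^2 .
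\end{equation}
We take for $X$ the logarithmic gradient of a Jastrow factor \cite{Ja} of range $\ell$. This leaves a nonnegative defect $D$, a soft potential of positive type, and a cubic term.

\medskip\noindent{\bf Cubic term.} One integration by parts at each dyadic scale bounds it by $\ell^2D+o(1)$.

\medskip\noindent{\bf Diagonalization.} We test $D$ against a second vector field, which carries the long-range Bogoliubov correlations and is switched off where the density fluctuation is large.

\medskip\noindent{\bf Attraction.} The last two steps require upper bounds on the correlation functions of the true ground state. We obtain them from a local stability inequality and the Feynman--Kac formula.

\medskip
{\em Comparison to the literature.} The stability proof combines geometric localization \cite{Lew}, a finite-range decomposition as in \cite{HS}, and a stopping rule for cubes as in \cite{LPS}. Subsolution estimates for reduced densities go back to \cite{HO}. Jastrow-type trial states go back to \cite{Dy}; see \cite{BBCOS} for their use at second order. We control ours by the Bochner method of \cite{BCDP}, which was applied to potentials of positive type in \cite{KKO}.

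\medskip\noindent{\bf Organization of the paper.} Section \ref{s:pre} contains preliminaries and Section \ref{s:cor} the correlation bounds. The three steps occupy Sections \ref{s:ren}, \ref{s:cub} and \ref{s:quad}. The trial state is analyzed in Section \ref{s:up}, and Theorem \ref{thm} is proved in Section \ref{s:end}.

\section{Preliminaries}\label{s:pre}

\subsection{Scattering solution}

Let $B_t$ be Brownian motion with generator $\Delta$. We use Khasminskii's lemma \cite{AS}: if $W\ge0$ and $\mathbb E\int_{t_0}^\tau W(t,B_t)\dd t\le\frac12$ for every starting time $t_0$ and starting point, then $\mathbb E\exp\int_0^\tau W(t,B_t)\dd t\le2$. Put
\[
\beta=\alpha+b,\qquad w_0(x)=\frac{a+\frac b2(1-x_3^2/|x|^2)}{|x|},\qquad
\hat w_0=\frac{G_\infty}{2k^2},\quad G_\infty=8\pi\Big(a+b\frac{k_3^2}{k^2}\Big).
\]

\begin{lemma}[Scattering solution]\label{lem:sc}
There is a solution $f=1-\omega\in W^{2,q}_{\rm loc}$, $q<\infty$, with $\inf f>0$ and $\omega\ge c\alpha/(1+|x|)$. Moreover $a>0$, and $|\nabla^j(\omega-w_0)|\le C_j|x|^{-2-j}\log|x|$ for large $|x|$.
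\end{lemma}

\begin{proof}
Since $|P|\le C(1+|x|)^{-3}$ and $b$ is small, $f(x)=\mathbb E_x\exp(-\frac12\int_0^\infty V(B_t)\dd t)$ is bounded by Khasminskii's lemma. It is bounded away from zero by Jensen's inequality, and $\omega=(-2\Delta)^{-1}(Vf)=O(\log|x|/|x|)$. Write $Vf=bP+g$ with $g=V_0f-bP\omega$, and note that
\[
(-2\Delta)^{-1}P=\phi*\phi*\frac{1-x_3^2/|x|^2}{2|x|}\ge0 .
\]
As $g\in L^1$ and $g=O(|x|^{-4}\log|x|)$, we get $\omega=O(1/|x|)$ and then $g=O(|x|^{-4})$. This gives the asymptotics for $j=0$. Interior estimates for $2\Delta(\omega-w_0)=bP\omega$, valid for large $|x|$, give the rest.

Since $\omega$ increases with $V_0$, it suffices to prove the lower bound for $V_0=\alpha\1_{\{|x|\le1\}}$. In the norm $\sup(1+|x|)|\omega|$, the map $\omega\mapsto(-2\Delta)^{-1}(V\omega)$ has norm at most $C\beta$, and so does the function $(-2\Delta)^{-1}V$. The latter is at least $c\alpha/(1+|x|)$. Hence $\omega\ge(c\alpha-C\beta^2)/(1+|x|)$, and $\beta^2\le c_0\alpha$. Letting $x\to\infty$ along the third axis gives $a>0$.
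\end{proof}

\subsection{Scaling and screening}

Set $n=\rho^{-1/2}$ and divide all lengths by $n$. The density becomes $n$, and the potential becomes $V_n=n^2V_0(n\cdot)+\frac bnP_n$ with $P_n=n^3P(n\cdot)$. We have to show that the energy density is $4\pi an+e_2+o(1)$.

Fix a real radial $\xi\in C_c^\infty(B(0,1))$ with $\int_0^\infty t\hat\xi(t)^2\dd t=1$. Then
\begin{equation}\label{dec}
P_n(x-y)=\int_0^\infty\frac{\dd t}t\int\zeta_t(x-z)\zeta_t(y-z)\dd z,\qquad
\hat\zeta_t(k)=i\sqrt{8\pi}\,tk_3\,\hat\xi(tk)\hat\phi(k/n).
\end{equation}
With $\bar t=\max(t,1/n)$, the function $\zeta_t$ has mean zero, is supported in $B(0,2\bar t)$, and satisfies $|\zeta_t|\le C(t/\bar t)\bar t^{-3}$.

For $M\ge1$, let $V_n^M$ and $H^M$ be obtained by keeping only $t\le M$ in \eqref{dec}. The omitted part $P^>$ has the Fourier transform $8\pi k_3^2k^{-2}\mathfrak m(Mk)\hat\phi(k/n)^2\ge0$, where $\mathfrak m(k)=\int_{|k|}^\infty t\hat\xi(t)^2\dd t$. Its integral is $O(M^{-3})$, so for large $L$
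\begin{equation}\label{screen}
H\ge H^M-CM^{-3}N/n .
\end{equation}
Define the smooth symbol $G\ge8\pi a$ and the Bogoliubov kernel $w_B$ by
\[
G=8\pi\Big(a+b\frac{k_3^2}{k^2}(1-\mathfrak m(Mk))\Big),\qquad
2k^2\hat w_B(1+\hat w_B)=G,\quad\hat w_B>0 .
\]
Let $\hat\kappa$ be radial, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$, with $\hat\kappa$ and $1-\hat\kappa$ both squares of smooth functions. Put
\[
\kappa_r=r^{-3}\kappa(\cdot/r),\qquad w^\lambda=w_B-\kappa_\lambda*w_B,\qquad
I(w)=\int\Big(k^2\hat w_0^2-\frac G2+k^2\hat w\Big)\dk .
\]
If $G$ is replaced by $G_\infty$, then
\[
I(w_B)=\frac12\int\Big(\sqrt{k^4+2k^2G_\infty}-k^2-G_\infty+\frac{G_\infty^2}{2k^2}\Big)\dk=e_2,
\]
by the classical radial integral in each direction. The expression $k^2\hat w_B-G/2$ is Lipschitz in $G$, and $\int|G-G_\infty|=O(M^{-3})$. Hence
\begin{equation}\label{IM}
I(w^M)=e_2+O(M^{-3}).
\end{equation}

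\subsection{Notation}

We take the limits $L\to\infty$, $n\to\infty$ and $M\to\infty$ in this order. Kernels on $\R^3$ are periodized, and terms vanishing as $L\to\infty$ are omitted. The constant in $\lesssim$ may depend on $V$, $M$ and the order of a moment, but not on $n$ or $L$. The constants in $O(M^{-3})$ and $CM^{-3}$ do not depend on $M$.

We put $\mu=8\pi a$ and $\ell=n^{-\delta}$. The absolute constants $\delta$, $\gamma$, $k_0$ and $m$ are chosen in this order, and $c_0$ after them. We write $A\pr B$ for $A\lesssim n^{C\gamma}B$. Here and in $\ell^{-C}$, the exponent $C$ is absolute. We take $\delta$ so small that $\ell^{-C}\le n^{1/200}$, then $\gamma$ so small that $n^{C\gamma}\le\ell^{-1/10}$, and $k_0\ge10^3/\gamma$ a multiple of $4$.

Expectation is denoted by $\ex\cdot$, and $\av\cdot=|\Lambda|^{-1}\ex\cdot$. The $k$-point correlation function is $\rho_k$. We use
\[
\nu=\sum_i\delta_{x_i},\qquad\eta=\nu/n-1,\qquad\eta_r=\kappa_r*\eta,\qquad\sigma_r=(nr^3)^{-1/2}.
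\]
For stationary random fields, $\|F\|_q=\ex{|F(0)|^q}^{1/q}$, $\|F\|=\|F\|_2$ and $(F,F')=\av{\int F\cdot F'}$. Colons around a product of $\eta$'s mean that, after expanding, we sum over distinct particles only. Finally, $K_r$ stands for a nonnegative kernel with $K_r(x)\lesssim r^{-3}(1+|x|/r)^{-J}$ for every $J$. It may change from line to line.

\section{Correlation bounds for the ground state}\label{s:cor}

Let $E_N=\inf\sigma(H^M)$. Choose $N$ to minimize $E_N-\mu N$. This is possible because the dipolar part is bounded below by $-C_nN$, while the core energy grows like $N^2$ for fixed $L$. Let $\psi>0$ be the ground state. It is translation invariant, and it is also the ground state without symmetry constraint.

\begin{lemma}[Correlation bounds]\label{lem:cor}
For large $n$, the state $\psi$ satisfies
\begin{equation}\label{R}
\rho_k\lesssim n^{(1+2\gamma)k},\qquad k\le k_0 .
\end{equation}
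\end{lemma}

\subsection{Local stability}

Let $p(x)=\frac12e^{-|x|/R}$, where $|x|$ is the distance to $0$ in $\Lambda$ and $R$ is a large multiple of $M\beta/\alpha$. Write $p_i=p(x_i)$, and let $N_1$ be the number of particles in $B(0,1)$.

\begin{lemma}[Local stability]\label{lem:stab}
There are $c',C'>0$, independent of $n$ and $L$, such that for every real Lipschitz function $F$ on $\Lambda^N$, symmetric or not,
\begin{equation}\label{C}
\frac14\sum_i\int p_i|\nabla_i(F\psi)|^2+\frac{c'}n\ex{N_1^2F^2}\le\ex{|\nabla F|^2}+C'\Big\langle F^2\sum_ip_i\Big\rangle .
\end{equation}
Moreover $H^M\ge\frac12\sum_i-\Delta_i$ for every particle number.
\end{lemma}

\begin{proof}
In this proof $c$ and $C$ depend only on $\phi$.

\emph{Step 1: removing particles.} Let $\Psi=F\psi$, so that $\ex{\Psi,(H^M-E_N)\Psi}=\ex{|\nabla F|^2}$. For each subset $S$ of the labels, multiply $\Psi$ by $\prod_{i\in S}\sqrt{p_i}\prod_{i\notin S}\sqrt{1-p_i}$. In the variables outside $S$, use $H^M\ge E_{N-|S|}\ge E_N-\mu|S|$. Summing over $S$ and using the IMS formula, we obtain as quadratic forms
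\begin{equation}\label{rem}
H^M-E_N\ge\frac12\sum_i\nabla_i^*p_i\nabla_i+\sum_{i<j}\varpi(x_i,x_j)V_n^M(x_i-x_j)-C'\sum_ip_i ,
\end{equation}
where $\varpi(x,y)=p(x)+p(y)-p(x)p(y)$.

\emph{Step 2: dyadic cubes.} Tile $\Lambda$ by top cubes of side in $[32M,64M]$, with a uniformly random shift. Subdivide them dyadically down to minimal cubes of side in $[\frac1{4n},\frac1{2n})$. Assign the term $(t,z)$ of \eqref{dec} to the generation of side in $[16\bar t,32\bar t)$. Keep it if $B(z,2\bar t)$ lies in one cube, and divide it by the probability of this event, which is at least $(3/4)^3$. Split $\varpi(x,y)$ into $\varpi(z,z)$ and a remainder.

The dipolar part of \eqref{rem} is then the average over shifts of
\[
\sum_Qp_Q\sum_{i\ne j,\ x_i,x_j\in Q}(k_Q+k_Q')(x_i,x_j).
\]
Here $p_Q$ is the value of $p$ at the center of the top cube containing $Q$. The kernel $k_Q$ is positive semidefinite and has mean zero in each variable. If $Q$ has side $s_Q$, then
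\[
|k_Q|\le\frac{Cb}{n|Q|},\qquad|k_Q'|\le\frac{s_Q}R\,\frac{Cb}{n|Q|},
\]
and both kernels vanish for $s_Q<16/n$. On a top cube, $p/p_Q\in[0.9,1.1]$.

Fix a top cube $Q_0$, and let $m_Q$ be the number of particles in $Q$. We claim that $\frac18$ of the kinetic energy in $Q_0$, half of the core energy in $Q_0$, and the terms $k_Q+k_Q'$ with $Q\subset Q_0$ add up to at least
\begin{equation}\label{claim}
c\alpha\,m_{Q_0}(m_{Q_0}-1)/(n|Q_0|).
\end{equation}
Multiplying by $p_{Q_0}$, summing and averaging then gives \eqref{C}. Taking $p_Q=\varpi=1$ and omitting Step 1 gives the last assertion of the lemma.

Let $k_*=C_1\beta/\alpha$ with $C_1$ large. Call a cube crowded if it is not minimal and $m_Q>k_*$. Starting from $Q_0$, subdivide crowded cubes until a partition $\cF$ is reached. The configurations with a given $\cF$ and a given assignment of particles to its cubes form a product of cubes. So we may use Poincar\'e inequalities in each factor. Put $\Sigma=\sum_{Q\in\cF}m_Q(m_Q-1)/|Q|$.

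\emph{Step 3: the cubes of $\cF$.} In a minimal cube the core is at least $c\alpha/(n|Q|)$ for every pair. In any other $Q\in\cF$, give each pair the fraction $1/(8k_*)$ of its kinetic energy. For $\varphi$ on $Q\times Q$, let $T=\|\nabla\varphi\|^2$ and $Y=\|\varphi\|^2/(n|Q|)$. Subtract the mean in the first variable and use the Poincar\'e--Sobolev inequality. This gives
\[
\int_{|x-y|\le2t}\varphi^2\le Ct^2T+Ct^3nY,\qquad
\alpha n^2\int_{|x-y|\le1/n}\varphi^2\ge c\alpha Y-C\alpha T .
\]
Since $k_{Q'}$ has mean zero, the cubes $Q'\subset Q$ of side $t$ contribute at most
\[
\sum_{Q'}\Big|\int k_{Q'}\varphi^2\Big|\le\frac{Cb}{nt^2}\sqrt T\,\big(t^2T+t^3nY\big)^{1/2}
\le\frac{Cb}{nt}T+\frac{Cb}{\sqrt{nt}}\sqrt{TY}.
\]
The sum over $t\ge16/n$ is at most $Cb(T+\sqrt{TY})$. The kernels $k'_{Q'}$ contribute at most $CbT+C(bM/R)Y$. Altogether the pair energy is at least $c\alpha Y+(1/(8k_*)-C\beta^2/\alpha)T$. The bracket is positive by \eqref{ass}. Hence the cubes of $\cF$ contribute at least $c\alpha\Sigma/n$.

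\emph{Step 4: the crowded cubes.} If $Q_0$ is not crowded we are done. Otherwise we first show that
\begin{equation}\label{cov}
\sum_{Q\ \rm crowded}\frac{m_Q}{|Q|}\le\sum_{Q\in\cF}\frac{m_Q}{|Q|}\le\frac C{k_*}\Sigma .
\end{equation}
The first inequality is a geometric sum over ancestors. The second is clear for the cubes with $m_Q>k_*/8$. The remaining children of a crowded cube $Q^+$ contribute at most $8k_*/|Q^+|$. Descending from $Q^+$ through the most populated child, we reach some $Q^*\in\cF$ with $m_{Q^*}>k_*/8$. The sum of $1/|Q^+|$ over the ancestors of $Q^*$ is at most $1/|Q^*|$. This proves \eqref{cov}.

By positivity, $\sum_{i\ne j}k_Q\ge-Cbm_Q/(n|Q|)$. By \eqref{cov} these terms add up to at least $-Cb\Sigma/(k_*n)$. By the Cauchy--Schwarz inequality and \eqref{cov}, the sum of $m_Q^2/|Q|$ over the crowded cubes of one generation is at most $C\Sigma$. So the terms $k'_Q$ add up to at least $-C(bM/R)\Sigma/n$. Both errors are absorbed in $c\alpha\Sigma/n$. Since also $m_{Q_0}^2/|Q_0|\le C\Sigma$, we obtain \eqref{claim}.
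\end{proof}

\subsection{Local particle numbers}

Let $N_s$ be the number of particles in $B(0,s)$, and $s_0=n^{-4/5}$.

\begin{lemma}\label{lem:tail}
For fixed $q$ and $m$, and all $s\le1$, we have $\|N_s\|_q\lesssim1+ns^2$ and $\mathbb P(N_{s_0}\ge m)\lesssim n^{-m/25}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth cutoff, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,1)$. Put $\tilde N_s=\sum_i\chi(x_i/s)^2$. Covering and translation invariance give $\|N_s\|_q\lesssim\|\tilde N_s\|_q$ and $\|\sum p_i\|_q\lesssim\|\tilde N_1\|_q$. The function $F=(1+\tilde N_s)^q$ satisfies $|\nabla F|^2\lesssim s^{-2}(1+\tilde N_s)^{2q-1}$.

For $s=1$, the second term in \eqref{C} and H\"older's inequality give $\|\tilde N_1\|_{2q+2}\lesssim n$. For general $s$, the first term and Hardy's inequality in the unit ball give
\[
s^{-2}\ex{\tilde N_sF^2}\lesssim\Big\langle F^2\sum p_i\Big\rangle+s^{-2}\ex{(1+\tilde N_s)^{2q-1}} .
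\]
This proves the first claim.

For the second, let $y=(x_1,\dots,x_m)$, $s_1=n^{-3/5}$ and $F=(s_0+|y|)^{-m/10}\chi(|y|/s_1)$. By Hardy's inequality in $\R^{3m}$, the left side of \eqref{C} is at least $\frac{m^2}{40}\ex{|y|^{-2}F^2}$. On the other hand,
\[
|\nabla F|^2\le\tfrac{m^2}{50}|y|^{-2}F^2+C_ms_1^{-2-m/5}\1_{\{|y|\le s_1\}} .
\]
Where $\sum p_i\le n^{11/10}$, the last term of \eqref{C} is absorbed, because $|y|^{-2}\ge n^{6/5}$. The complementary event has probability $O(n^{-J})$ for every $J$. Summing over all $m$-tuples gives
\[
s_0^{-2-m/5}\,\mathbb P(N_{s_0}\ge m)\lesssim s_1^{-2-m/5}\big(1+\ex{N_{s_1}^m}\big)\lesssim s_1^{-2-m/5}.\qedhere
\]
\end{proof}

\subsection{Conclusion of Lemma \ref{lem:cor}}

Call a particle $x_j$ bad if $B(x_j,s_0/2)$ contains at least $m$ particles, or if $B(x_j,s)$ contains more than $n^\gamma(1+ns^2)$ particles for some $s\in[s_0/2,1]$. Otherwise call it good. By Lemma \ref{lem:tail}, a region of bounded size contains a bad particle with probability $\lesssim n^{3-m/25}$.

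Write a configuration as $(y,X')$ with $y\in\Lambda^k$, and let good and bad refer to $X'$ alone. Let $\psi'$ be the ground state of $N-k$ particles, and $\mathcal L=\Delta_{X'}+2\nabla\log\psi'\cdot\nabla_{X'}$. Since $E_N-E_{N-k}\le k\mu$, the function $\Phi=\psi/\psi'$ satisfies
\[
(-\Delta_y-\mathcal L-\cV_g-k\mu)\Phi\le\cV_b\Phi .
\]
Here $\cV_b$ is the sum of the negative parts $(V_n^M)_-$ over the pairs formed by some $y_i$ and a bad particle. Likewise $\cV_g$ is the sum over all other pairs containing some $y_i$.

We have $(V_n^M)_-\le C(b/n)\sum_tt^{-3}\1_{B(0,t)}$, with $t$ dyadic between $1/n$ and $CM$. Let $g_s$ be the largest number of good particles in a ball of radius $s$. Then $g_s\le m$ for $s\le s_0/4$, and $g_s\lesssim n^\gamma(1+ns^2+ns^3)$ in general. Put $\tau=n^{-4\gamma}$. Whatever the path of $X'$, the expected time integral over $[0,\tau]$ of the attraction of one Brownian particle to the good particles is at most
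\[
Cb\sum_{1/n\le s\le\sqrt\tau}\log(2+ns)\frac{g_s}{ns}+C\frac{b\tau}n\sum_{\sqrt\tau\le t\le CM}\frac{g_t}{t^3}\le Cbm+o(1).
\]
The sums are dyadic and $C$ depends only on $\phi$. A pair $y_i,y_j$ contributes at most $Cb$. Since $b\le c_0$, Khasminskii's lemma gives $\mathbb E\exp(2\int_0^\tau\cV_g)\le2$ if $c_0$ is small in terms of $k_0$ and $m$.

Now apply Duhamel's formula, the Feynman--Kac formula and the Cauchy--Schwarz inequality. Then integrate over $X'$ against the invariant measure $\psi'^2$ of $\mathcal L$. This yields
\[
\rho_k\lesssim e^{\tau\Delta}\rho_k+\int_0^\tau e^{t\Delta}\mathcal B\,\dd t,\qquad
\mathcal B(y)=\frac{N!}{(N-k)!}\int\cV_b^2\psi^2\,\dd X' .
\]
By H\"older's inequality and Lemma \ref{lem:tail}, the first term is $\lesssim((1+n\tau)\tau^{-3/2})^k\lesssim n^{(1+2\gamma)k}$. The potential $\cV_b$ is $\lesssim n^2$ times the number of bad particles within distance $CM$ of the $y_i$. So on every unit cube, with $q=2k$,
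\[
\|\mathcal B\|_{L^q}\lesssim(\sup\rho_k)^{1-1/q}\,n^7\,n^{(3-m/25)/(2q)}\le(\sup\rho_k)^{1-1/q},
\]
provided $m\ge25(3+28k_0)$. Since $q>3k/2$, the time integral is bounded pointwise by a constant times the same quantity. As $\sup\rho_k<\infty$, we obtain \eqref{R}. \qed

\section{The renormalized energy}\label{s:ren}

Let $w=w^\ell$, or $w=w^M+v$ with $v$ a fixed even Schwartz function. With $f_n=f(n\cdot)$ and $\chi$ as above, define
\[
\mathfrak y=-\log f_n-w_0/n,\qquad u=\chi\mathfrak y+w/n,\qquad X_i=-\sum_{j\ne i}\nabla u(x_i-x_j).
\]
Thus $e^{-u}$ is essentially the scattering solution at short distances, truncated at the range of $w$.

Lemma \ref{lem:sc} gives $|\nabla^j\mathfrak y|\lesssim n^{-2}|x|^{-2-j}\log(2+n|x|)$ for $|x|\ge C/n$, and $|\nabla\mathfrak y|\lesssim1/(n|x|^2)$ everywhere. The symbol $\hat w$ is smooth of order $-2$, and $\hat w-\hat w_0$ is of order $-4$ at infinity. By dyadic decomposition, $w$ decays rapidly, $w-w_0$ is bounded, and
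\begin{equation}\label{ub}
\begin{gathered}
|\nabla^j(w-w_0)|\lesssim\ell^{-C}|x|^{\frac12-j}(1+|x|)^{-\frac32}\quad(j=1,2),\\
|\nabla u|\lesssim\frac1{n|x|^2},\qquad\|\nabla(\chi\mathfrak y)\|_{L^1}\pr n^{-2}.
\end{gathered}
\end{equation}
For a state with positive wave functions, define
\begin{gather*}
d_i=\nabla_i\log\psi-X_i,\qquad D=\av{\textstyle\sum_i|d_i|^2},\qquad\hat U=G-2k^2\hat w(1+\hat w),\\
\cC=n^3\iint\nabla u(y)\cdot\nabla u(z)\,\ex{{:}\eta(0)\eta(y)\eta(z){:}}\,\dd y\,\dd z .
\end{gather*}

\begin{lemma}[Energy identity]\label{lem:id}
Consider a translation invariant state with positive wave functions, possibly mixing particle numbers, that satisfies \eqref{R}. Then
\begin{equation}\label{id}
\av{H^M-\mu N}=-4\pi an+I(w)+D+\frac n2(\eta,U*\eta)-\cC+\mathcal E,
\end{equation}
where $|\mathcal E|\pr\ell^{-C}(n^{-1/20}+\|\eta_r\|+\|\eta_r\|^2)$ for $r\simeq n^{-1/10}$.
\end{lemma}

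\begin{proof}
Apply \eqref{gsr}. In the three-body part of $\sum|X_i|^2$, write the measure $\nu$ of the central particle as $n+n\eta$. Since $\int\nabla u=0$, we get $\av{H^M}=D-\cC+\av{\sum_{i<j}W(x_i-x_j)}$ with
\[
W=V_n^M+2\Delta u-2|\nabla u|^2-2n(k^2\hat u^2)^\vee .
\]
Write $u=-\log f_n+u_1$, where $u_1=(w-w_0)/n-(1-\chi)\mathfrak y$. The scattering equation gives
\[
V_n^M+2\Delta u-2|\nabla u|^2=-\tfrac bnP^>+2\Delta u_1+4\nabla u_1\cdot\nabla\log f_n-2|\nabla u_1|^2 .
\]
The Fourier transform of $-bP^>+2\Delta(w-w_0)$ is $G-2k^2\hat w$, up to a Schwartz function of size $n^{-2}$ vanishing at $0$. Call the corresponding kernel $W_0$. Then $W=U/n+W'$ with
\[
W'=\frac{W_0}n-2\Delta((1-\chi)\mathfrak y)+4\nabla u_1\cdot\nabla\log f_n-2|\nabla u_1|^2
-2\big(k^2\hat{\chi\mathfrak y}\,(\hat w+n\hat u)\big)^\vee .
\]
The first, second and last terms have integral zero. The other two are bounded together by $\ell^{-C}n^{-2}|x|^{-5/2}(1+|x|)^{-3/2}$, up to a logarithm, and their gradients lose one power of $|x|$ for $|x|\ge C/n$. The last term is a convolution of $\nabla(\chi\mathfrak y)$ with $\nabla(w+nu)$. Hence
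\[
\|W'\|_{L^1}\pr\ell^{-C}n^{-2},\qquad\|W'(\cdot+z)-W'\|_{L^1}\pr\ell^{-C}n^{-2}(|z|+1/n)^{1/2}.
\]
Replacing $\nabla u_1$ by $\nabla(w-w_0)/n$ and $\nabla\log f_n$ by $-\nabla w_0/n$, we find
\[
\frac{n^2}2\int W'=\int k^2(\hat w_0^2-\hat w^2)\dk+O(n^{-1/4}).
\]
By \eqref{R}, replacing $W'$ by $\kappa_r*\kappa_r*W'$ in the expectation costs $\pr\ell^{-C}r^{1/2}$. Expanding the smoothed term in $\eta_r$ shows that $\av{\sum_{i<j}W'}=\frac{n^2}2\int W'$, up to an error of the form $\mathcal E$.

Finally $\hat U(0)=\mu$, so that
\[
\av{\tfrac1n\textstyle\sum_{i<j}U(x_i-x_j)-\mu N}=-4\pi an+\frac n2(\eta,U*\eta)-\frac{U(0)}2\big(1+\ex{\eta_r}\big).
\]
The constants add up to $I(w)$.
\end{proof}

\section{The cubic term}\label{s:cub}

In this section and the next, the state is $\psi$ and $w=w^\ell$. All scales are dyadic multiples of $\ell$. Put
\[
S^2=1+\ell^3\big(D+n\|\eta_{2\ell}\|^2\big).
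\]

\begin{lemma}[Cubic term]\label{lem:cub}
We have $|\cC|\pr\ell S^2+\ell^{3/2}S\sqrt D$.
\end{lemma}

We shall use two facts repeatedly. The first is integration by parts:
\begin{equation}\label{ibp}
\av{\textstyle\sum_i\operatorname{div}_iY_i}=-2\av{\textstyle\sum_iY_i\cdot(X_i+d_i)} .
\end{equation}
The second is Markov's inequality. If a field satisfies $\|A\|_{k_0/2}\pr\bar A$, then $|A|\pr\bar A$ outside an event of probability $n^{-500}$. We then say that $A$ is \emph{dominated} by $\bar A$, and we replace $A$ by $\bar A$ in expectations. The resulting errors are $O(n^{-100})$ by H\"older's inequality and \eqref{R}. For $r\gtrsim n^{-1/3}$, \eqref{R} shows that $K_r*\nu/n$ and $\eta_r$ are dominated by $1$.

Let $\pi_r=\kappa_r-\kappa_{2r}$ and $w_r=\pi_r*w$. Then $w=\sum_{r\le\ell}w_r$ and $|\nabla^jw_r|\lesssim r^{2-j}K_r$. The function $\hat w_r$ is supported in $\frac1{2r}\le|k|\le\frac2r$. Fix $s\simeq n^{-3/10}$.

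\subsection{Smooth test fields}

\begin{lemma}\label{lem:N}
Let $Y$ be a stationary random vector field with Fourier support in $|k|\le2/r$, where $n^{-1/3}\le r\le\ell$. Then
\[
\av{\textstyle\sum_iX_i\cdot Y(x_i)}=-n(\nabla\kappa_s*w*\eta,Y)+n\mathcal N,
\]
where
\[
|\mathcal N|\pr\big(s^2+n^{-1/2}\sigma_r\big)\|\nabla Y\|
+\sum_{s\le t\le r}t^2\sup\ex{|\eta_{t/4}||\eta_{t/4}||\nabla Y|}
+\sum_{\substack{s\le t\le\ell\\t>r}}t\sup\ex{|\eta_{r/4}||\eta_{t/2}||Y|}.
\]
The suprema are over the three points at which the fields are evaluated.
\end{lemma}

\begin{proof}
The kernel $g=\nabla(u-\kappa_s*w/n)$ is odd, with $n\int|x||g|\pr s^2$ and $\int|x|^2|g|^2\pr n^{-2}$. Symmetrize its contribution in $i$ and $j$, and use $|\nabla Y|\lesssim K_r*|\nabla Y|$. The contribution is then $\lesssim n\|A\|\,\|\nabla Y\|$, where
\[
A=\frac1n\sum_{i\ne j}|x_i-x_j||g(x_i-x_j)|\int_0^1K_r\big(\cdot-x_j-t(x_i-x_j)\big)\dd t .
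\]
The two pairs in $A^2$ share zero, one or two particles. Accordingly \eqref{R} gives $\|A\|^2\pr s^4+s^4\sigma_r^2+\sigma_r^2/n$.

The remaining kernel $\kappa_s*w/n$ has zero gradient at the origin. It gives the stated main term, together with
\[
-n\sum_{t\ge s}\av{\textstyle\iint\eta(x)\eta(y)\nabla w_t(x-y)\cdot Y(x)}.
\]
For $t\le r$, symmetry lets us replace $Y(x)$ by $\frac12(Y(x)-Y(y))$. In every term, the Fourier supports let us replace $\eta$ by the stated smoothed fields. The bound follows from $|\nabla w_t|\lesssim tK_t$.
\end{proof}

\subsection{Density fluctuations}

\begin{lemma}\label{lem:two}
For $r\le2\ell$ we have $\|\eta_r\|\pr S\sigma_r$.
\end{lemma}

\begin{proof}
For $r\lesssim n^{-1/3}$ this follows from \eqref{R}. Let $\Gamma=\max_{n^{-1/3}\le r\le2\ell}\|\eta_r\|/\sigma_r$. For $n^{-1/3}\le r\le\ell$, set $\zeta=\pi_r*\eta$ and $Y=\nabla\Delta^{-1}\pi_r*\zeta$. Then $\|Y\|\lesssim r\|\zeta\|$ and $\|\nabla Y\|\lesssim\|\zeta\|$.

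Apply \eqref{ibp} with $Y_i=Y(x_i)$. The left side is $n\|\zeta\|^2$ minus a self-term of size $\pr r^{-3}$. The term with $d_i$ is $\pr\sqrt{nD}\,r\|\zeta\|$. For the term with $X_i$ use Lemma \ref{lem:N}. Its main term is $O(nr^2\|\zeta\|^2)$ and is absorbed. In each triple product, dominate the first factor by $1$. We obtain
\[
\|\zeta\|\pr\sigma_r+r\sqrt{D/n}+\Gamma\sum_{t\le\ell}t^2\sigma_t\lesssim\sigma_r(S+\ell^2\Gamma).
\]
Since $\eta_r=\eta_{2\ell}+\sum_{r\le t\le\ell}\pi_t*\eta$, it follows that $\Gamma\pr S+\ell^2\Gamma$. Hence $\Gamma\pr S$.
\end{proof}

\subsection{Conclusion of Lemma \ref{lem:cub}}

Let $h=|\nabla u|$, so that $n\int h\pr\ell$. The kernels $\nabla u$ and $n^{-1}\sum_{r\ge1/n}\nabla w_r$ differ by $\pr n^{-2}$ in $L^1$. By \eqref{R}, replacing the first by the second changes $\cC$ by $\pr\ell$. So it suffices to bound the $O(\log^2n)$ terms
\[
\cC_{r,r'}=n\av{\textstyle\iiint T\,{:}\eta(x)\eta(y)\eta(z){:}},\qquad T=\nabla w_r(x-y)\cdot\nabla w_{r'}(x-z),
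\]
with $1/n\le r\le r'\le\ell$. We claim that $T$ can be replaced by $\operatorname{div}_y\Xi$, where
\[
|\Xi(x,y,z)|\lesssim r^3K_r(x-y)K_{r'}(x-z)
\]
and $\Xi$ has frequencies at most $4/r$ in $x$ and $z$. If $r'<8r$, take $\Xi=-w_r(x-y)\nabla w_{r'}(x-z)$. Otherwise symmetrize $T$ in $x$ and $y$. The result is $\lesssim r^2K_r(x-y)K_{r'}(x-z)$ and has frequencies $\simeq1/r$ in $y$. Applying $\nabla_y\Delta_y^{-1}$ to it gives $\Xi$.

Let $\eta^j=\eta-\delta_{x_j}/n$ and $Y_j=\iint\Xi(x,x_j,z)\,{:}\eta^j(x)\eta^j(z){:}$. Then $\cC_{r,r'}=\av{\sum_j\operatorname{div}_jY_j}$, and we apply \eqref{ibp}. For any $0\le h'\le h$, \eqref{R} gives
\begin{equation}\label{crude}
\av{\textstyle\sum_{j\ne l}h'(x_j-x_l)|Y_j|}\pr nr^3\Big(n\int h'+\frac1{nr^2}\Big).
\end{equation}
The last term comes from $x_l$ being one of the particles in $Y_j$, and uses $K_r*h\lesssim1/(nr^2)$.

\emph{Case 1: $r\le n^{-1/3}$.} By \eqref{crude} with $h'=h$, the term with $X_j$ is $\pr\ell$. Counting coincidences in $|Y_j|^2$ gives $\av{\sum|Y_j|^2}\pr nr^6(1+\sigma_r^2)^2\lesssim1/n$. So the term with $d_j$ is $\pr\sqrt{D/n}$.

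\emph{Case 2: $r>n^{-1/3}$.} Undo the colons and restore the particle $j$. This gives $|Y_j|\lesssim r^3(K_r*F)(x_j)$, where
\[
F=\big(|\eta_{r/4}|+\sigma_r^2\big)\,K_{r'}*\big(|\eta_{r/4}|+\sigma_r^2\big)+\sigma_r^2K_r*\nu/n .
\]
By Lemma \ref{lem:two} and domination, $\ex F\pr S^2\sigma_r^2$ and $\|F\|\pr S\sigma_r$. The term with $d_j$ is therefore $\pr\sqrt{nD}\,r^3S\sigma_r\le\ell^{3/2}S\sqrt D$.

For the term with $X_j$, split $h=h_1+h_2$, where $h_1$ is the restriction of $h$ to $|x|\le1/(nr^2)$. By \eqref{crude}, $h_1$ contributes $\pr r$. The kernel $h_2\lesssim nr^4$ contributes $\lesssim nr^3\ex{AF}$, where
\[
A=\frac1n\sum_{j\ne l}h_2(x_j-x_l)K_r(\cdot-x_j).
\]
Expand a moment of $A$, use \eqref{R}, and integrate out one pair at a time. A pair with two, one or no new particles gives a factor $\pr\ell$, $\sigma_r^2\ell$ or $\sigma_r^2nr^4=r$, respectively. So $A$ is dominated by $\ell$, and $h_2$ contributes $\pr\ell S^2$. \qed

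\section{The last quadratic step}\label{s:quad}

\begin{lemma}[Lower bound]\label{lem:low}
For fixed $M$ and $n\to\infty$,
\[
|\Lambda|^{-1}\min_N(E_N-\mu N)\ge-4\pi an+e_2-CM^{-3}-o(1).
\]
\end{lemma}

\begin{proof}
We may assume that the left side is at most $-4\pi an+e_2$. Put $\eps=\ell^2$ and $\Omega=\hat\kappa(\ell k)\hat w_B=\hat w_B-\hat w$. Then
\[
\hat U=2k^2\Omega(1+2\hat w+\Omega)\ge0,
\]
and $\hat U\ge8\pi a$ for $|k|\le1/\ell$. Lemmas \ref{lem:cub} and \ref{lem:two} give
\[
|\cC|+|\mathcal E|\le\tfrac\eps2D+C'\ell^{4/5}S^2
\]
with a constant $C'$. Since $I(w)=O(\ell^{-3})$, \eqref{id} first shows that $S\lesssim1$. It then gives
\begin{equation}\label{low1}
\av{H^M-\mu N}\ge-4\pi an+I(w)+\frac D{1+\eps}+\frac n2(\eta,U*\eta)-o(1).
\end{equation}

\emph{The test field.} Let $\tilde\eta=\eta_{\ell/2}$ and $L_1=n^{1/100}$. Let $q$ be the convolution of $\tilde\eta^2$ with the probability density proportional to $(1+|x|/L_1)^{-4}$. Put $\theta=\Theta(n^{4/5}q)$, where $0\le\Theta\le1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Since $|\tilde\eta|\lesssim K_\ell*|\tilde\eta|$, we have $\tilde\eta^2\lesssim(L_1/\ell)^3q$. Together with Lemma \ref{lem:two}, this gives
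\begin{equation}\label{theta}
|\nabla\theta|\lesssim L_1^{-1},\qquad|\theta\tilde\eta|\lesssim n^{-3/8},\qquad\mathbb P(q\ge n^{-4/5})\pr\ell^{-3}n^{-1/5}.
\end{equation}
Define
\[
Z=-\nabla w_*{}*(\theta\tilde\eta),\qquad\hat w_*=\frac{(1-\hat\kappa(Mk))\,\Omega}{1+\eps\hat w_B}.
\]
For $j=0,1$ we have $|\nabla^jZ|\lesssim\ell^{-C}n^{-3/8}$ and $\|\nabla^jZ\|\pr\ell^{-C}n^{-1/2}$. The Cauchy--Schwarz inequality and \eqref{ibp} give
\begin{equation}\label{test}
\frac D{1+\eps}\ge-\av{\textstyle\sum_i\big(\operatorname{div}_iZ(x_i)+2X_i\cdot Z(x_i)+(1+\eps)|Z(x_i)|^2\big)} .
\end{equation}
We evaluate the three terms, writing multipliers by their symbols.

\emph{The last term.} We have $\av{\sum|Z(x_i)|^2}=n\|Z\|^2+n(\eta_{\ell/4},|Z|^2)$, and the second summand is $\pr\ell^{-C}n^{-3/8}$.

\emph{The middle term.} Use Lemma \ref{lem:N} with $r=\ell$. Its error is
\[
n|\mathcal N|\pr\ell^{-C}\big(n^{1/2}s^2+n^{-1/2}+s^{-1}n^{-3/8}\big)=o(1).
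\]
Thus $\av{\sum X_i\cdot Z(x_i)}=n(\tilde\eta,k^2\hat w\hat w_*\,\theta\tilde\eta)+o(1)$.

\emph{The divergence.} Differentiating the argument of $Z$ gives $n(\tilde\eta,k^2\hat w_*\,\theta\tilde\eta)$. Differentiating $\tilde\eta$ with respect to $x_i$ gives
\[
-\frac1n\av{\textstyle\sum_i\int\theta(y)\nabla w_*(x_i-y)\cdot\nabla\kappa_{\ell/2}(x_i-y)\dd y}=-\int k^2\hat w_*\dk+o(1),
\]
by \eqref{theta} and $\av N=n(1+\ex{\tilde\eta})$. The derivative $\nabla_i\theta(y)$ vanishes unless $q(y)\in[n^{-4/5},2n^{-4/5}]$. There the Cauchy--Schwarz inequality gives $|\tilde\eta\nabla_i\theta|\lesssim\ell^{-C}L_1^{3/2}/n$. By \eqref{theta}, this contributes $\pr\ell^{-C}L_1^{3/2}n^{-1/5}=o(1)$.

\emph{Conclusion.} Define smooth compactly supported symbols $A_1,A_2$ by
\[
A_1^2=k^2\hat w_*(1+2\hat w),\qquad A_2^2=(1+\eps)k^2\hat w_*^2 .
\]
The right side of \eqref{test} equals
\[
\int k^2\hat w_*\dk-n(A_1\tilde\eta,A_1\theta\tilde\eta)-n\|A_2\theta\tilde\eta\|^2+o(1).
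\]
By \eqref{theta}, $\|[A_j,\theta]\tilde\eta\|\lesssim\ell^{-C}L_1^{-1}\|\tilde\eta\|$. Since $0\le\theta\le1$, the two quadratic terms are together at least $-n(\eta,(A_1^2+A_2^2)\eta)-o(1)$. From $\hat w_*+\eps\hat w_*^2\le\Omega$ we get $A_1^2+A_2^2\le\hat U/2$. So these terms are compensated by the potential term in \eqref{low1}, and
\[
\av{H^M-\mu N}\ge-4\pi an+I(w+w_*)-o(1).
\]
Finally $I(w+w_*)=I(w^M)+O(\eps/\ell)$, and \eqref{IM} completes the proof.
\end{proof}

\section{The trial state}\label{s:up}

\begin{lemma}[Upper bound]\label{lem:up}
For fixed $M$ and large $n$ there is a state with $\ex N=n|\Lambda|$ and $\operatorname{Var}N\le2n|\Lambda|$ such that
\[
\av H\le4\pi an+e_2+CM^{-3}+o(1).
\]
\end{lemma}

\subsection{Construction}

The function $w^M$ is bounded below and decays rapidly. So there is a Schwartz function $v=\sum_{j\ge0}c_je^{-|x|^2/(4^jL_2^2)}$, with $c_j\ge0$ and $\sum_jc_j$ bounded uniformly in $L_2\ge1$, such that $w=w^M+v\ge\1_{\{|x|\le1\}}$. Take $L_2$ so large that $-\Delta v(0)\le M^{-3}$.

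Near the origin $u=-\log f_n+O(1/n)$. Lemma \ref{lem:sc} and the choice of $v$ thus give, for large $n$,
\[
0\le u\lesssim(1+n|x|)^{-1},\qquad\int u\lesssim\frac1n,\qquad\int u^2\lesssim n^{-2},\qquad n\hat u\ge-o(1).
\]

Our state gives the wave function $\prod_{i<j}e^{-u(x_i-x_j)}$ the weight $z^N/N!$. We choose $z$ so that $\ex N=n|\Lambda|$. Then $D=0$. With $\lambda_x=z\exp(-2u*\nu(x))$, the correlation functions are
\begin{equation}\label{gnz}
\rho_k(x_1,\dots,x_k)=\prod_{i<j}e^{-2u(x_i-x_j)}\ex{\lambda_{x_1}\cdots\lambda_{x_k}} .
\end{equation}
By Jensen's inequality, $n=\ex{\lambda_0}\ge ze^{-2n\int u}$. Hence $\lambda_x\le z\lesssim n$, and \eqref{R} holds.

\subsection{A Poincar\'e inequality}

Let $\partial_xF$ be the change in $F$ when a particle is added at $x$. For $F$ growing at most polynomially in $N$, we claim that
\begin{equation}\label{P}
\operatorname{Var}F\le2\Big\langle\int\lambda_x(\partial_xF)^2\dd x\Big\rangle .
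\end{equation}
First condition on $N\le N_0$, so that $\lambda_x=0$ when $N=N_0$. The operator $\mathcal A=\partial^*\partial$ associated with the form on the right is then bounded, and its kernel consists of the constants. Explicitly,
\[
\mathcal AF(X)=\sum_{x\in X}\partial_xF(X\setminus x)-\int\lambda_x\partial_xF(X)\dd x .
\]
Let $r_{xy}=e^{-2u(x-y)}\1_{\{N+1<N_0\}}$. Square the last formula and convert sums over particles into integrals against $\lambda$. This gives the Bochner identity \cite{BCDP}
\[
\ex{(\mathcal AF)^2}=\ex{F\mathcal AF}+\Big\langle\iint\lambda_x\lambda_y\big[(1-r_{xy})\,\partial_xF\,\partial_yF+r_{xy}(\partial_x\partial_yF)^2\big]\Big\rangle .
\]
Since $1-e^{-2u}=2u+O(u^2)$, the kernel $1-r_{xy}$ is bounded below by $-o(1/n)$ as an operator. As $\lambda\lesssim n$, we get $\mathcal A^2\ge\frac12\mathcal A$. Letting $N_0\to\infty$ proves \eqref{P}.

\subsection{Conclusion of Lemma \ref{lem:up}}

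By \eqref{P},
\begin{equation}\label{S}
\operatorname{Var}\int g\,\dd\nu\le2n\|g\|_{L^2}^2 .
\end{equation}
This bounds $\operatorname{Var}N$ and gives $\|\eta_r\|\lesssim\sigma_r$. So $\mathcal E=o(1)$ in \eqref{id}.

The variable $\mathfrak e_x=\lambda_x/n-1$ has mean zero, and $|\partial_y\mathfrak e_x|\lesssim u(x-y)$. Applying \eqref{P} to $\mathfrak e_x$ and to $\mathfrak e_x^2$ gives $\|\mathfrak e_x\|_4\lesssim n^{-1/2}$. Now expand \eqref{gnz} in the $\mathfrak e_{x_i}$ and in $e^{-2u_{ij}}-1$, where $u_{ij}=u(x_i-x_j)$. We obtain
\[
|\ex{{:}\eta(x_1)\eta(x_2)\eta(x_3){:}}|\lesssim n^{-3/2}+\frac1n\sum_{i<j}u_{ij}+u_{12}u_{13}+u_{12}u_{23}+u_{13}u_{23}.
\]
Since $\int|\nabla u|\lesssim1/n$ and $|\nabla u|*u\lesssim n^{-2}\log n$, it follows that $|\cC|\lesssim n^{-1/2}$.

Since $\hat w\ge\hat w^M$, we have $\hat U\le G\1_{\{|k|\le2/M\}}$. By \eqref{S}, $\frac n2(\eta,U*\eta)\le CM^{-3}$, and in the same way $\av{H-H^M}\le CM^{-3}$. Finally $I(w)=I(w^M)-\Delta v(0)$. The lemma follows from \eqref{id} and \eqref{IM}. \qed

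\section{Conclusion of Theorem \ref{thm}}\label{s:end}

\subsection{Lower bound}

Let $N/|\Lambda|\to n$. By \eqref{screen} and Lemma \ref{lem:low},
\[
|\Lambda|^{-1}\inf\sigma(H)\ge\mu n-4\pi an+e_2-CM^{-3}-o(1).
\]
Here $\mu n=8\pi an$. Let $n\to\infty$ and then $M\to\infty$, and undo the scaling.

\subsection{Upper bound}

It remains to fix the particle number. We return to the original units. Given $\epsilon>0$, Lemma \ref{lem:up} provides for every small $\rho'$ a state with density $\rho'$, with $\operatorname{Var}N\le2\ex N$, and with energy density at most
\[
e^*(\rho')=4\pi a\rho'^2+(e_2+\epsilon)\rho'^{5/2}.
\]
Take $\rho'=(1+t)\rho$ with $t>0$ small, and let $N/L^3\to\rho$.

By \eqref{screen} and Lemma \ref{lem:stab}, $H$ is at least half its kinetic energy minus a constant times the particle number. By Chebyshev's inequality, some sector with $N'\in[N,(1+2t)N]$ particles has energy at most $(e^*(\rho')+o(1))L^3$. Its kinetic energy is at most $C_\rho L^3$.

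Trace out $N'-N$ particles. This multiplies the kinetic energy by $N/N'$ and the interaction energy by $N(N-1)/(N'(N'-1))$. Hence
\[
e_+(\rho)\le e^*((1+t)\rho)+C_\rho t .
\]
Letting $t\to0$ gives $e_+(\rho)\le e^*(\rho)$ for all small $\rho$. Since $\epsilon$ was arbitrary, Theorem \ref{thm} is proved. \qed

\end{document}
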